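# Random data for quasilinear hyperbolic systems: the threshold 1 + d/4, and vacuum spacetimes below H²

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every symmetrizable quasilinear hyperbolic system on $\mathbb T^d$ is almost surely locally well-posed for Gaussian data of regularity $s>1+d/4$. The classical deterministic condition is $s>1+d/2$. A counterexample shows that $1+d/4$ is sharp for the class of systems and random data we consider. For the compressible Euler equations in dimensions two and three, the theorem gives unique classical solutions at regularities where the deterministic problem is ill-posed. We also solve quasilinear wave systems and the Einstein vacuum equations on $\mathbb T^3$ with random data of regularity $s>11/6$, below the level of bounded $L^2$ curvature.

## 1. Introduction

Deng, Nahmod and Yue [DNY2, §9, Open problem 2] ask for a random data theory for quasilinear dispersive equations, including wave equations, and for its well-posedness threshold. We treat the hyperbolic case. On $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ consider

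$$\partial_tu+\sum_{l=1}^dA^l(t,u)\partial_lu=B(t,u),\qquad u(0)=f,\tag{1}$$

where $u$ takes values in an open set $\mathcal O\subset\mathbb R^n$. The coefficients are smooth, and there is a smooth symmetric positive definite matrix $S(t,u)$ such that every $SA^l$ is symmetric.

### Previous results

* **General systems.** Problem (1) is locally well-posed in $H^s$ for $s>1+d/2$ (Kato [K], Majda [M]). There is no general $L^p$ theory for $p\neq2$, even with constant coefficients (Brenner [Bre]).
* **Compressible Euler.** In 3D, velocity and density may be taken in $H^{s}$, $s>2$, if the vorticity is smoother (Wang [W]; Disconzi–Luo–Mazzone–Speck [DLMS]). Andersson and Zhang [AZ] allow vorticity in $H^2$ in the isentropic case, or in $H^{3/2+}$ when $s=5/2$. Euler and ideal MHD are ill-posed in $H^2$ in 3D and in $H^{7/4}$ in 2D (An–Chen–Yin [ACY]).
* **Quasilinear waves in 3D.** The general condition $s>2$ of Smith and Tataru [ST] is sharp (Lindblad [L]). It can be lowered for the minimal surface equation, which has a null structure [AIT].
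* **Einstein vacuum equations.** In wave coordinates they are well-posed for $s>2$ [KR] and ill-posed for $s=2$ [EL]. The bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel [KRS] reaches $s=2$ in another gauge. Rougher solutions are known when there is extra regularity in some directions [LR].
* **Random data.** Bringmann [Bri] solved $\Box u=|\nabla u|^2$ on $\mathbb R^3$ for Wiener-randomized $H^s$ data with $s\ge1.984$. Camps, Gassot and Ibrahim [CGI] adapted his method to the Schrödinger half-wave equation. Both equations have a constant-coefficient principal part.

I know of no earlier almost sure well-posedness theorem below the deterministic threshold for a hyperbolic equation whose principal part depends on the solution.

### The random data

The letters $N,M$ denote dyadic integers $\ge1$, and $W^{r,p}$ is the Bessel potential space.

**Definition.** A random series $f=\sum_Nf_N$ belongs to $\mathcal D(\sigma,p)$ if

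$$f_N=\bar f_N+\sum_{i\le LN^d}c_{N,i}\,\gamma_{N,i}\,e_{N,i},\qquad \|\bar f_N\|_2+\|(c_{N,i})_i\|_{\ell^p}\le LN^{-\sigma}$$

for some constant $L$, where:

* the $\gamma_{N,i}$ are independent real random variables with $\mathbb Ee^{t\gamma_{N,i}}\le e^{t^2/2}$ for all real $t$, and everything else is deterministic;
* $\bar f_N$ and $e_{N,i}$ are $\mathbb R^n$-valued trigonometric polynomials with frequencies $|k|\le LN$;
* $\|\sum_ia_ie_{N,i}\|_2\le\|a\|_{\ell^2}$ for all $a$, as holds for an orthonormal family.

The basic example is the real Gaussian field

$$\mathsf G^s=\sum_{k\in\mathbb Z^d}\langle k\rangle^{-s-d/2}\gamma_ke^{2\pi ik\cdot x},$$

where the $\gamma_k$ are standard Gaussian vectors, independent apart from $\gamma_{-k}=\bar\gamma_k$. Almost surely $\mathsf G^s\in C^{s'}$ for all $s'<s$, and $\mathsf G^s\notin H^s$.

This field belongs to $\mathcal D(s+d/2-d/p,\,p)$ for every $p$. So does the series obtained by putting random signs on the Meyer wavelet coefficients of any function in $W^{s,p}$. The class $\mathcal D(\sigma,p)$ is preserved by adding a fixed $H^\sigma$ function and by applying a real bounded Fourier multiplier.

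### New results

Let $u_N$ be the smooth solution of (1) with data $\sum_{M\le N}f_M$.

**Theorem A.** *Let $f\in\mathcal D(\sigma,4)$ with $\sigma>1+d/2$, and let $1+d/4<r<\sigma-d/4$.*

*(i) Almost surely on the event $f(\mathbb T^d)\subset\mathcal O$, there is $T>0$ such that (1) has a unique solution $u\in C^1([0,T]\times\mathbb T^d)$. For large $N$ the solutions $u_N$ exist on $[0,T]$, and they converge to $u$ in $C([0,T];W^{r,4})$.*

*(ii) Suppose that $\mathcal O=\mathbb R^n$ and that $A^l,B,S,S^{-1}$ are bounded with all their derivatives. Then for each $\lambda\ge1$, outside an event of probability at most $Ce^{-c\lambda^2}$, one can take $T=\lambda^{-C_0}$, and $\|u\|_{C([0,T];W^{r,4})}\le C\lambda$. Any two solutions obtained with the same $\lambda$ satisfy $\|u-\tilde u\|_{C([0,T];L^2)}\le C\|f-\tilde f\|_2$. The constants depend only on the system and on $L,\sigma,r$.*

Since the constants are uniform, (ii) also gives stability under mollification of the data.

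Theorem A applies to a smooth function plus $\mathsf G^s$ whenever $s>1+d/4$. For the compressible Euler equations away from vacuum, with vorticity and entropy, this means

$$s>7/4\ \text{ in 3D},\qquad s>3/2\ \text{ in 2D}.$$

No extra regularity of vorticity or entropy is needed. The same holds for ideal compressible MHD, after projecting the magnetic field onto divergence-free fields. For $d\ge5$ the range extends below the scaling exponent $d/2$.

**Theorem B.** *For every $d\ge1$ there is a system (1), with $B=0$ and symmetric $A^l$ that are smooth in $t$ and linear in $u$, with the following property. For every $s\in(1,1+d/4)$ there is a centered Gaussian $f\in\mathcal D(s+d/2,\infty)$ such that, almost surely:*

* *$f\in C^{s'}$ for all $s'<s$;*
* *(1) has no $C^1$ solution on any interval $[0,T]$;*
* *the lifespan of $u_N$ tends to $0$.*

These data obey the same coefficient bound as $\mathsf G^s$. Moreover $\mathcal D(s+d/2,\infty)\subset\mathcal D(s+d/2-d/p,p)$, so Theorem A is false if $\mathcal D(\sigma,4)$ is replaced by $\mathcal D(\sigma,p)$ for any $p>4$.

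The last result concerns systems on $\mathbb T^3$ of the form

$$\partial_t^2u=2g^{0j}(u)\partial_j\partial_tu+g^{ij}(u)\partial_i\partial_ju+Q(u,\partial u).\tag{2}$$

Here $\partial=(\partial_t,\nabla)$, the scalar functions $g^{0j},g^{ij}$ and the map $Q$ are smooth, and $(g^{ij})$ is symmetric positive definite.

For the Einstein equations, fix $\tau\ne0$ and put

$$\Sigma=\sum_{k\ne0}|k|^{-s-1/2}\,\Pi_k\gamma_k\,e^{2\pi ik\cdot x}.$$

The $\gamma_k$ are now standard Gaussian symmetric matrices, and $\Pi_k$ is the orthogonal projection onto the trace-free matrices annihilating $k$. We shall see that there is a unique positive $\phi\in\bigcap_{q<\infty}W^{2,q}$ with

$$-8\Delta\phi+\tfrac23\tau^2\phi^5=|\Sigma|^2\phi^{-7}.\tag{3}$$

By the conformal method, the metric $h=\phi^4\delta$ and the second fundamental form $\mathrm{II}=\phi^{-2}\Sigma+\frac\tau3h$ satisfy the vacuum constraints.

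**Theorem C.** *Let $11/6<r<s\le2$ and $\mathcal X=W^{r,18/5}\times W^{r-1,18/5}$. Almost surely there is $T>0$ for which the following hold.*

*(i) System (2), with coefficients defined on all of $\mathbb R^n$ and independent data $(\mathsf G^s,\mathsf G^{s-1})$, has a unique solution with $(u,\partial_tu)\in C([0,T];\mathcal X)$. It is the limit in this space of the solutions with dyadically truncated data.*

*(ii) The data $(h,\mathrm{II})$ have a $C^1$ development $g$ on $[0,T]\times\mathbb T^3$, with $\mathrm{Ric}(g)=0$ in distributions. It is a limit in $C([0,T];\mathcal X)$ of smooth vacuum metrics, and is the unique solution in that class of the reduced equations in wave coordinates with its data. Yet $\mathrm{II}\notin H^{s-1}$, and in particular $\nabla\mathrm{II}\notin L^2$.*

### Method and scope

We use the adapted linear evolution of [Bri] and [CGI], which is related to [Bo] and [DNY1]. The data are added one dyadic block at a time. Each new block is propagated by a linear equation whose coefficients depend only on the earlier, independent blocks.

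In [Bri, CGI] this evolution is controlled by showing that each unit frequency block remains localized. That fails for (1), where a frequency of size $N$ can move by an amount comparable to $N$. We use the full linearized equation and only its boundedness on $L^2$ (Lemma 2). Unitarity of an adapted evolution has been exploited for semilinear Schrödinger equations, for instance in [BCST]. The counterexample uses the Rudin–Shapiro construction [R].

The sharpness in Theorem B concerns the whole class: its system is non-autonomous and its Gaussian law is not translation invariant. I do not claim that $7/4$ is optimal for Euler, or $11/6$ for Einstein. Our data also do not include Fourier randomizations of arbitrary $H^s$ functions. Thus Theorem C lowers the exponent of [Bri] for a different class of data.

Throughout, $P_K=\chi(D/K)$, where $\chi\in C_c^\infty$ is even, $0\le\chi\le1$, and $\chi=1$ near $0$.

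## 2. Proof of Theorem A

### Reduction to (ii)

Fix a compact set $\mathcal K\subset\mathcal O$. Take cutoffs $\chi_1,\chi_2\in C_c^\infty(\mathbb R\times\mathcal O;[0,1])$ with $\chi_1=1$ near $[0,1]\times\mathcal K$ and $\chi_2=1$ on $\operatorname{supp}\chi_1$. The system with coefficients $\chi_1A^l,\chi_1B$ has symmetrizer $\chi_2S+(1-\chi_2)I$ and satisfies the assumptions of (ii).

By (ii), almost surely its solutions $u_N$ converge in $C^1$ on some time interval. If $f(\mathbb T^d)\subset\mathcal K$, then for large $N$ they stay in $\{\chi_1=1\}$ for a short time independent of $N$. Exhausting $\mathcal O$ by countably many compact sets gives existence in (i). Uniqueness of $C^1$ solutions is classical, by the $L^2$ estimate for differences. From now on we assume the hypotheses of (ii).

### Two lemmas

The linearization of (1) at $u$ is

$$\mathcal L_uw=\partial_tw+A^l(u)\partial_lw+(D_uA^l(u)w)\,\partial_lu-D_uB(u)w.$$

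We use the classical theory of smooth solutions ([M, Ch. 2], [T, Ch. 16]). They exist locally, depend continuously on the data, and continue as long as $\|u\|_{W^{1,\infty}}$ stays bounded. Call a solution *controlled* on a time interval if $\|u(t)\|_{W^{1,\infty}}\le\lambda^2$ there.

**Lemma 1.** *Fix an integer $m\ge1$. There are $C$ and $C_0\ge4$ such that, if $\lambda\ge1$, $t\le\lambda^{-C_0}$, and $u,\tilde u$ are controlled on $[0,t]$, then*

$$\|u(t)\|_{H^m}\le C(1+\|u(0)\|_{H^m})\quad\text{for smooth }u,\tag{4}$$

$$\|w(t)\|_2\le C\|w(0)\|_2+C\int_0^t\|\mathcal L_uw\|_2,\tag{5}$$

*and $\|u(t)-\tilde u(t)\|_2\le C\|u(0)-\tilde u(0)\|_2$.*

*Proof.* These are the standard energy estimates, obtained by differentiating $\int S(t,u)w\cdot w$. For the first and last statements take $w=\partial_x^\alpha u$ and $w=u-\tilde u$. The coefficients have bounded derivatives, so by the Gagliardo–Nirenberg–Moser inequalities the growth rates are bounded by a polynomial in the $W^{1,\infty}$ norms. For large $C_0$ all Gronwall factors are therefore bounded independently of $\lambda$. ∎

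**Lemma 2.** *Let $\mathcal T$ be a deterministic operator on $L^2(\mathbb T^d;\mathbb R^n)$ of norm at most $1$. For $K\ge1$ and $\mu>0$,*

$$\mathbb P\big(\|P_K\mathcal Tf_N\|_4>\mu K^{d/4}N^{-\sigma}\big)\le Ce^{-c\mu^2}.$$

*Proof.* Bernstein's inequality gives $\|P_K\mathcal T\bar f_N\|_4\le CK^{d/4}N^{-\sigma}$.

Put $h_i=P_K\mathcal Te_{N,i}$, so that $\|h_i\|_2\le1$. By Bernstein again, $|\sum a_ih_i(x)|\le CK^{d/2}\|a\|_{\ell^2}$ for all $a$ and $x$. By duality in each component, $\sum_i|h_i(x)|^2\le CK^d$. Cauchy–Schwarz now gives

$$\int\Big(\sum_ic_{N,i}^2|h_i|^2\Big)^2\le\int\Big(\sum_ic_{N,i}^4|h_i|^2\Big)\Big(\sum_i|h_i|^2\Big)\le CK^dN^{-4\sigma}.$$

For $q\ge4$, the Minkowski and Khintchine inequalities yield

$$\Big\|\sum_ic_{N,i}\gamma_{N,i}h_i\Big\|_{L^q_\omega L^4_x}\le C\sqrt q\,K^{d/4}N^{-\sigma}.$$

Apply Markov's inequality with $q$ a small multiple of $\mu^2$. ∎

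### The exceptional event

Choose $\varepsilon\in(0,1)$ with $(1+\varepsilon)(r+d/4)+2\varepsilon\le\sigma$. Put

$$K=N^{1+\varepsilon},\qquad b_N=K^{-r}N^{-\varepsilon},\qquad\text{so that}\quad K^{d/4}N^{-\sigma}\le N^{-\varepsilon}b_N.$$

Fix an integer $m$ so large that $K^{r+d/4-m}N^m\le b_N$ for all $N$. Let $T=\lambda^{-C_0}$, with $C_0$ from Lemma 1. We may assume that $\lambda$ is large, since otherwise the probability bound is trivial.

Let $u_{1/2}$ be the solution with zero data. It is constant in $x$ and bounded on $[0,1]$. Let $E_N$ be the event that $u_N$ exists on $[0,T]$ with $\sup_t\|u_N\|_{W^{1,\infty}}<\lambda^2$. This is an open condition on the finitely many variables $\gamma_{M,i}$ with $M\le N$.

On $E_{N/2}$ define the **adapted linear evolution** $F_N$ by

$$\mathcal L_{u_{N/2}}F_N=0,\qquad F_N(0)=f_N.$$

Consider the event

$$\mathcal B_N=\{\|f_N\|_4>\lambda b_N\}\cup\Big(E_{N/2}\cap\Big\{\sup_{t\le T}\|P_KF_N(t)\|_4>\lambda b_N\Big\}\Big).$$

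Lemma 2, with $\mathcal T=I$ and cutoff $CN$, bounds the probability of the first set by $Ce^{-c\lambda^2N^{2\varepsilon}}$.

For the second set, condition on the $\gamma_{M,i}$ with $M\le N/2$. The propagator of $\mathcal L_{u_{N/2}}$ is then deterministic and is bounded on $L^2$ by (5), while the law of $f_N$ is unchanged. So for each fixed $t$, Lemma 2 gives $\|P_KF_N(t)\|_4\le\lambda b_N/2$ except with probability $Ce^{-c\lambda^2N^{2\varepsilon}}$.

To obtain the supremum in time, write $A^l\partial_lF_N=\partial_l(A^lF_N)-(\partial_lA^l)F_N$. Outside the first set, the equation and (5) give

$$T\|\partial_tP_KF_N\|_4\le CTK^{d/4}(K+\lambda^2)\|f_N\|_2\le CK^{1+d/4}\lambda b_N.$$

It therefore suffices to test $CK^{1+d/4}$ equally spaced times. Hence

$$\mathbb P\Big(\bigcup_N\mathcal B_N\Big)\le\sum_NCK^{1+d/4}e^{-c\lambda^2N^{2\varepsilon}}\le Ce^{-c\lambda^2}.$$

Fix an outcome outside this union.

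### Induction on frequency

We claim that every $u_N$ exists on $[0,T]$ and satisfies

$$\|u_N(t)-u_{N/2}(t)\|_{W^{r,4}}\le C_1\lambda N^{-\varepsilon},\tag{6}$$

with $C_1$ independent of $N$ and $\lambda$. At $t=0$ this follows from $\|f_N\|_4\le\lambda b_N$.

Assume the claim up to $N/2$. Since $W^{r,4}\subset C^1$, summing (6) gives $\|u_{N/2}\|_{W^{1,\infty}}\le C(1+C_1)\lambda\le\lambda^2/2$. Thus $E_{N/2}$ holds. The same bound holds for $u_N$ at all times at which (6) holds. By continuity and the continuation criterion, it suffices to prove (6) on any interval $[0,T']\subset[0,T]$ on which $u_N$ is controlled.

Write $u=u_{N/2}$ and $v=u_N-u$. By (4), $\|v\|_{H^m}\le C\lambda N^m$. Our choice of $m$ gives

$$\|(1-P_K)v\|_{W^{r,4}}\le CK^{r+d/4-m}\|v\|_{H^m}\le C\lambda b_N.$$

Put $Z(t)=\lambda b_N+\sup_{t'\le t}\|P_Kv(t')\|_4$. Then

$$\|v\|_4\le CZ,\qquad\|\nabla v\|_4\le CKZ,\qquad\|v\|_{W^{r,4}}\le CK^rZ.\tag{7}$$

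Subtracting the equations for $u_N$ and $u$ gives

$$\begin{aligned}\mathcal L_uv={}&-[A^l(u+v)-A^l(u)]\partial_lv-[A^l(u+v)-A^l(u)-D_uA^l(u)v]\partial_lu\\&+B(u+v)-B(u)-D_uB(u)v.\end{aligned}$$

Thus $|\mathcal L_uv|\le C|v||\nabla v|+C\lambda^2|v|^2$, and so $\|\mathcal L_uv\|_2\le C\lambda^2KZ^2$. Since $v-F_N$ vanishes at $t=0$, (5) gives

$$\|v(t)-F_N(t)\|_2\le CT\lambda^2KZ(t)^2.$$

By Bernstein's inequality and the bound on $P_KF_N$,

$$Z\le2\lambda b_N+CT\lambda^2K^{1+d/4}Z^2.$$

We have $K^{1+d/4}b_N\le1$ and $T\lambda^3\le\lambda^{-1}$. So the continuous function $Y=Z/(\lambda b_N)$ satisfies $Y(0)\le2$ and $Y\le2+C\lambda^{-1}Y^2$. For large $\lambda$ it cannot reach $3$. Now (7) gives (6), with a constant that does not depend on the induction hypothesis.

By (6), $u_N$ converges in $C([0,T];W^{r,4})$ to a limit of norm at most $C\lambda$. By the equation, $\partial_tu_N$ converges uniformly, so the limit is a $C^1$ solution. The difference estimate is in Lemma 1. ∎

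## 3. Proof of Theorem B

In Section 2 the quadratic remainder has $L^2$ norm about $N^{1-2s}$. We build a system that produces a remainder of this size and focuses it at scale $N^{-1}$. This creates a gradient of size about $N^{2+d/2-2s}$.

### The system

For $j\ge j_0$, with $j_0$ large, put

$$N=N_j=2^{2^j},\qquad\theta=\theta_j=2^{-j^2},\qquad h=\frac1{20N},\qquad I_j=[2^{-j},2^{1-j}].$$

Note that $N_{j+1}=N_j^2$. Also $\theta_j$ decays faster than every power of $2^{-j}$, but more slowly than every power of $N_j^{-1}$.

Let $q=d+1$. The unknown is $u=(a^0,\dots,a^q,z)\in\mathbb R^{q+1}\times\mathbb R^2$. Put

$$V(u)=\sum_{b=0}^q(-1)^{q-b}\binom qb a^b.$$

Let $y_1,\dots,y_m$ list the vectors $2^{-i}\mathbf e_l$ with $j^2<i\le2^j$ and $1\le l\le d$. Then $2^m=(\theta N)^d$. Let $\Pi_\nu$ be the orthogonal projection of $\mathbb R^2$ onto $\mathbb R(1,0)$ for odd $\nu$, and onto $\mathbb R(1,1)$ for even $\nu$.

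Consider the following evolutions, each run for $0\le\tau\le1$. Components that are not mentioned stay fixed.

1. $\partial_\tau a^b=bh\,\partial_1a^b$ for $0\le b\le q$.
2. $\partial_\tau z=\theta^d\,V(u)\,\partial_1z$.
3. $\partial_\tau z=\Pi_\nu(y_\nu\cdot\nabla)z$, successively for $\nu=1,\dots,m$.
4. $\partial_\tau z^1=\theta z^1\partial_1z^1$, followed by $\partial_\tau z^1=-2\theta z^1\partial_1z^1$.

All are symmetric systems with coefficients of size $O(\theta)$. Each coefficient is constant or linear in $u$; this is the meaning of "linear" in the statement.

Divide the first half of $I_j$ into $m+4=O(2^j)$ equal intervals and run one evolution on each. Use a time change whose derivative is a rescaled fixed smooth bump, positive inside the interval and flat at its ends. Define the coefficients on the second half of $I_j$ by odd reflection about the midpoint. Set them to zero outside $\bigcup I_j$.

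On $I_j$ the $k$-th time derivative of the coefficients is $O_k(4^{j(k+1)}\theta_j)$, which tends to $0$. So the system is smooth, including at $t=0$.

By uniqueness, a $C^1$ solution on $I_j$ is even about the midpoint. It therefore takes the same value at both ends. By continuity at $t=0$, any $C^1$ solution on $[0,2^{1-j}]$ satisfies

$$u(2^{-j})=u(0).\tag{8}$$

Let $\zeta$ be the value of $z^1$ just before stage 4 on $I_j$. That stage provides a $C^1$ solution of Burgers' equation with data $\zeta$ for times in $[-\theta,\theta]$. Its characteristics cannot cross, so

$$\|\partial_1\zeta\|_\infty\le\theta^{-1}.\tag{9}$$

### Focusing

Stage 3 acts by $U=U_m\cdots U_1$, where $U_\nu z=(I-\Pi_\nu)z+\Pi_\nu z(\cdot+y_\nu)$. This is a unitary Fourier multiplier, and

$$Uz=\sum_{\epsilon\in\{0,1\}^m}M_\epsilon\,z\Big(\cdot+\sum_\nu\epsilon_\nu y_\nu\Big).$$

Each $M_\epsilon$ is a product of $m$ orthogonal projections onto lines, and consecutive lines meet at angle $\pi/4$. Thus $\|M_\epsilon\|=2^{-(m-1)/2}$. The points $\sum\epsilon_\nu y_\nu$ are distinct elements of the grid $\mathbb G=(N^{-1}\mathbb Z/\mathbb Z)^d$.

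Fix a nonzero real even $\beta\in C_c^\infty$ supported in $\{1\le|\xi_1|\le2,\ |\xi|\le3\}$. Put $\varphi=N^{-d/2}\sum_k\beta(k/N)e^{2\pi ik\cdot x}$. By Plancherel and Poisson summation,

$$\|\varphi\|_2\sim1,\qquad\sum_{y\in\mathbb G}|\varphi(x+y)|\lesssim N^{d/2},\qquad\|\partial_1^{-1}\varphi\|_1\lesssim N^{-1-d/2}.$$

Hence $\kappa=\kappa_j:=U^*(\varphi,0)$ has the same spectrum as $\varphi$ and satisfies

$$\|\kappa\|_2\sim1,\qquad\|\kappa\|_\infty\lesssim2^{-m/2}N^{d/2}=\theta^{-d/2}.\tag{10}$$

### The data

Let $\Lambda_j=\{k\in\mathbb Z^d:10N\le k_1\le11N,\ |k_l|\le N\text{ for }l\ge2\}$, and write $\Delta_ha=a(\cdot+h\mathbf e_1)-a$. With independent real standard Gaussians $\gamma_k,\gamma_k'$, put

$$\alpha_j=N^{-s-d/2}\sum_{k\in\Lambda_j}(\gamma_k\cos2\pi k\cdot x+\gamma_k'\sin2\pi k\cdot x),$$

$$V_j=\Delta_h^q\alpha_j,\qquad z_j=-\theta^{d/2}N^{-1}\partial_1(V_j\kappa_j).$$

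Let $f_{N_j}=(\alpha_j,\dots,\alpha_j,z_j)$, and let all other blocks vanish.

By (10) and Bernstein's inequality, the linear map $\alpha_j\mapsto z_j$ is bounded on $L^2$ and on $L^\infty$, uniformly in $j$. Hence $f\in\mathcal D(s+d/2,\infty)$. A Gaussian union bound on a grid of $CN^d$ points and the Borel–Cantelli lemma give, almost surely,

$$\|\alpha_j\|_\infty+\|z_j\|_\infty\le C_\omega2^jN_j^{-s}.\tag{11}$$

In particular $f\in C^{s'}$ for all $s'<s$.

On $\Lambda_j$ we have $|e^{2\pi ik_1h}-1|\ge1$, so $V_j(x)$ has variance $\gtrsim N^{-2s}$ at every $x$. The variables $X_j=\|V_j\kappa_j\|_2^2$ are independent, with $\mathbb EX_j\gtrsim N_j^{-2s}$ and $\mathbb EX_j^2\le3(\mathbb EX_j)^2$. By Paley–Zygmund and the second Borel–Cantelli lemma, almost surely

$$X_j\ge cN_j^{-2s}\quad\text{for infinitely many }j.\tag{12}$$

### Breakdown

Fix an outcome satisfying (11) and (12), and a large $j$ as in (12). Let $j\le J\le\infty$, and put $\alpha=\sum_{i\le J}\alpha_i$ and $z=\sum_{i\le J}z_i$. Suppose that a $C^1$ solution with data $(\alpha,\dots,\alpha,z)$ exists on $[0,2^{1-j}]$. All constants below are independent of $J$.

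By (8), the solution enters $I_j$ with its initial value. After stage 1, $V(u)$ equals $V:=\Delta_h^q\alpha$. We have $\|\Delta_h^q\alpha_i\|_\infty\lesssim\min(1,N_i/N)^q\|\alpha_i\|_\infty$. Since $q>s>1$, (11) gives

$$\|V\|_\infty+N^{-1}\|\nabla V\|_\infty\le C_\omega2^jN^{-s}.$$

Stage 2 replaces $z$ by $\tilde z=z\circ\Psi_{\theta^d}$, where $\Psi$ is the flow of $V\mathbf e_1$. Choose $\mu$ with $1-1/s<\mu<\min(1,s-1)$. Then $\|z\|_{C^{1,\mu}}\le C_\omega$. From $\tilde z-z=\int_0^{\theta^d}(V\partial_1z)\circ\Psi_\tau\,d\tau$ we obtain

$$\tilde z=z+\theta^dV\partial_1z+E,$$

$$\|E\|_\infty\le C_\omega\big(\theta^{2d}\|V\|_\infty\|\nabla V\|_\infty+\|V\|_\infty^{1+\mu}\big)\le C_\omega4^j\theta^{2d}N^{1-2s}.$$

The last inequality uses $s(1+\mu)>2s-1$.

Now pair $\tilde z$ with $\kappa$. On the spectra of $\kappa$, $\alpha_i$ and $z_i$, the quantity $|k_1|$ lies in $[N,2N]$, $[10N_i,11N_i]$ and $[8N_i,13N_i]$ respectively. Therefore $\langle z,\kappa\rangle=0$, and $\langle\Delta_h^q\alpha_i\,\partial_1z_{i'},\kappa\rangle=0$ unless $i=i'\ge j$.

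By (11), the terms with $i=i'>j$ sum to $O_\omega(4^jN^{2-4s})$, which is smaller than the bound for $E$. The term $i=i'=j$ is

$$\langle V_j\partial_1z_j,\kappa\rangle=\theta^{d/2}N^{-1}\|\partial_1(V_j\kappa)\|_2^2\ge\theta^{d/2}NX_j.$$

Since $4^j\theta^{d/2}\to0$, for large $j$ satisfying (12) we get

$$\langle\tilde z,\kappa\rangle\ge\tfrac c2\,\theta^{3d/2}N^{1-2s}.$$

On the other hand, $\zeta$ is the first component of $U\tilde z$. By (9),

$$\langle\tilde z,\kappa\rangle=\langle\zeta,\varphi\rangle\le\|\partial_1\zeta\|_\infty\|\partial_1^{-1}\varphi\|_1\le C\theta^{-1}N^{-1-d/2}.$$

Together these give $N^{2+d/2-2s}\le C\theta^{-1-3d/2}$. This is false for large $j$, because $s<1+d/4$.

So there are arbitrarily large $j$ such that, for every $J\in[j,\infty]$, no $C^1$ solution exists on $[0,2^{1-j}]$. The case $J=\infty$ gives nonexistence, and finite $J$ gives the statement on lifespans. ∎

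## 4. Proof of Theorem C

For $s<2$, the linearization of (2) contains a term $w\,\partial^2u$ that is not bounded in $L^2$. We therefore run the argument in

$$\mathcal H=H^{5/6}\times H^{-1/6}.$$

Write $\mathbf u=(u,\partial_tu)$ and $Ju=(u,\partial u)$, and abbreviate (2) as $\partial_t^2u=G(u)\nabla\partial u+Q(Ju)$. The coefficients may now be defined only for $u$ in an open set $\mathcal O$.

### Deterministic estimates

Let $\mathcal A=W^{r-1,18/5}$. Since $r-1>5/6=3/(18/5)$, this is an algebra of continuous functions, and composition with a smooth function preserves its bounded sets. We have $\|Ju\|_{\mathcal A}\sim\|\mathbf u\|_{\mathcal X}$ and $\|Ju\|_{H^{-1/6}}\sim\|\mathbf u\|_{\mathcal H}$. Moreover,

$$\|\Gamma w\|_{H^\beta}\lesssim\|\Gamma\|_{\mathcal A}\|w\|_{H^\beta}\quad(|\beta|\le\tfrac56),\qquad\|w\nabla\Gamma\|_{H^{-1/6}}\lesssim\|\Gamma\|_{\mathcal A}\|w\|_{H^{5/6}}.\tag{13}$$

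For $\beta=5/6$, the first bound follows from the fractional Leibniz rule and $H^{5/6}\subset L^{9/2}$, since $\frac5{18}+\frac29=\frac12$. Duality and interpolation give the other values of $\beta$. The second bound follows from $w\nabla\Gamma=\nabla(\Gamma w)-\Gamma\nabla w$.

Let $\mathcal P_u=\partial_t^2-G(u)\nabla\partial$, and let $\mathcal L_u$ be the full linearization of (2).

**Lemma 3.** *Let $u$ be smooth on $[0,T]$, $T\le1$, with values in a fixed compact subset of $\mathcal O$ and $\|\mathbf u\|_{\mathcal X}\le R$. Then*

$$\|\mathbf w(t)\|_{\mathcal H}\le C_R\|\mathbf w(0)\|_{\mathcal H}+C_R\int_0^t\|\mathcal P_uw\|_{H^{-1/6}},$$

*and the same holds with $\mathcal L_u$ in place of $\mathcal P_u$.*

*Proof.* Put $g^{00}=-1$. Consider $\partial_\alpha(g^{\alpha\beta}(u)\partial_\beta w)=0$ in the variables $(w,\pi)$, where $\pi=\partial_tw-g^{0j}\partial_jw$. The coefficients have Lipschitz norm at most $C_R$. The usual energy estimate bounds the propagator on $H^1\times L^2$, forward and backward in time.

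The propagator preserves the form $\int(w\pi'-w'\pi)$. By duality it is bounded on $L^2\times H^{-1}$, and by interpolation on $\mathcal H$. By (13), the $\mathcal H$ norms of $(w,\pi)$ and $\mathbf w$ are comparable.

Both $\mathcal P_uw$ and $\mathcal L_uw$ differ from $-\partial_\alpha(g^{\alpha\beta}\partial_\beta w)$ by terms $\Gamma Jw$ and $\Gamma w\nabla\partial u$ with $\|\Gamma\|_{\mathcal A}\le C_R$. By (13), these have $H^{-1/6}$ norm at most $C_R\|\mathbf w\|_{\mathcal H}$. Duhamel's formula and Gronwall's lemma finish the proof. ∎

We also use the classical fact that a smooth solution of (2) continues as long as $Ju$ stays in a compact set. During that time, for $t\le1$,

$$\|\mathbf u(t)\|_{H^{m+1}\times H^m}\le C_m(1+\|\mathbf u(0)\|_{H^{m+1}\times H^m}),\tag{14}$$

where $C_m$ depends only on $m$ and that compact set [T, Ch. 16].

### A general criterion

Let $\xi_N$ be independent standard Gaussian vectors of dimension $O(N^3)$, and let $\mathcal F_N=\sigma(\xi_M:M\le N)$. From here on, implicit constants may be random but do not depend on $N$.

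**Proposition 4.** *Let $\mathbf U_N$ be smooth $\mathcal F_N$-measurable data for (2). Suppose that almost surely:*

*(a) The $\mathbf U_N$ are bounded in $\mathcal X$, their first components take values in a compact subset of $\mathcal O$, and $\|\mathbf U_N\|_{H^{m+1}\times H^m}\lesssim_mN^m$ for all $m$.*

*(b) For $N\ge2$, $\mathbf U_N-\mathbf U_{N/2}=\mathcal M_N\xi_N+\boldsymbol\rho_N$. Here $\mathcal M_N$ is an $\mathcal F_{N/2}$-measurable linear map with smooth values, and for every $\varepsilon>0$,*

$$\|\mathcal M_N\|_{\ell^2\to\mathcal H}\lesssim N^{-s-2/3},\qquad\|\boldsymbol\rho_N\|_{\mathcal H}\lesssim_\varepsilon N^{2-2s+\varepsilon}.$$

*Then almost surely there is $T>0$ such that the corresponding solutions $\mathbf u_N$ converge in $C([0,T];\mathcal X)$. The limit is the unique solution in this space with data $\lim\mathbf U_N$.*

*Proof.* As in Section 2, we may assume $\mathcal O=\mathbb R^n$: outside a compact set, interpolate $g$ with the Minkowski metric and cut off $Q$. Fix a small $\varepsilon>0$ and put $K=N^{1+\varepsilon}$. We write $N^{a+}$ for $N^{a+C\varepsilon}$, with $C$ an absolute constant.

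Fix an integer $R$. When $\|\mathbf U_N\|_{\mathcal X}<R$, let $T_N$ be the largest time $\le1$ up to which $\|\mathbf u_N\|_{\mathcal X}\le R$. It is $\mathcal F_N$-measurable.

*The adapted evolution.* On $[0,T_{N/2}]$ solve $\mathcal L_{u_{N/2}}F=0$ with data $\mathcal M_N\xi_N$, and put $\tilde F=P_KF$. Condition on $\mathcal F_{N/2}$. By Lemma 3 and Bernstein's inequality, $K\tilde F(t,x)$ and $J\tilde F(t,x)$ are centered Gaussians with standard deviation at most $C_RK^{5/3}\|\mathcal M_N\|$.

The equation and (13) give $\|\partial_t^2F\|_{H^{-7/6}}\le C_R\|\mathbf F\|_{\mathcal H}$. So these two fields have Lipschitz constant in $(t,x)$ at most $C_RK^{8/3}\|\mathcal M_N\||\xi_N|$. Almost surely $|\xi_N|\le N^2$ for large $N$. A union bound on a grid of $N^C$ points and the Borel–Cantelli lemma give, almost surely for every $R$,

$$K\|\tilde F\|_\infty+\|J\tilde F\|_\infty\lesssim N^\varepsilon K^{5/3}\|\mathcal M_N\|\lesssim N^{1-s+}\quad\text{on }[0,T_{N/2}].\tag{15}$$

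In particular $\|\tilde{\mathbf F}\|_{\mathcal X}\lesssim N^{r-s+}\lesssim1$.

*The remainder.* Fix such an outcome and take $R>3+\sup_N\|\mathbf U_N\|_{\mathcal X}$. Work on $[0,\min(T_N,T_{N/2})]$ and put

$$u=u_{N/2},\qquad v=u_N-u,\qquad w=v-F,\qquad\tilde w=v-\tilde F=P_Kw+(1-P_K)v.$$

By (a) and (14), $(1-P_K)\mathbf v$ is $O(N^{-10})$ in every fixed Sobolev norm. Let $W(t)=\|\mathbf w(t)\|_{\mathcal H}+N^{-10}$. Bernstein's inequality gives

$$\|\tilde{\mathbf w}\|_{\mathcal H}\lesssim W,\qquad\|\nabla\partial\tilde w\|_2\lesssim K^{7/6}W,\qquad\|\tilde{\mathbf w}\|_{\mathcal X}\lesssim K^{r-1/6}W.\tag{16}$$

By Taylor's formula, $\mathcal L_uw=\mathcal L_uv$ is a sum of terms

$$\Gamma\,v\,\nabla\partial v,\qquad\Gamma\,v\,v\,\nabla\partial u,\qquad\Gamma\,Jv\,Jv,\qquad\text{with }\|\Gamma\|_{\mathcal A}\le C_R.$$

Expand the products as

$$v\nabla\partial v=\tilde w\nabla\partial v+\tilde F\nabla\partial\tilde w+\tilde F\nabla\partial\tilde F,\qquad vv=\tilde wv+\tilde F\tilde w+\tilde F\tilde F,$$

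and likewise for $Jv\,Jv$. Using (13), (15), (16) and $\|\mathbf v\|_{\mathcal X}\le2R$, we obtain

$$\begin{aligned}\|v\nabla\partial v\|_{H^{-1/6}}&\lesssim W+N^{7/6-s+}W+N^{2-2s+},\\ \|vv\|_{H^{5/6}}&\lesssim W+N^{1-2s+},\\ \|Jv\,Jv\|_{H^{-1/6}}&\lesssim W+N^{2-2s+}.\end{aligned}$$

By (13) again, $\|\mathcal L_uw\|_{H^{-1/6}}\lesssim W+N^{2-2s+}$. Since $\mathbf w(0)=\boldsymbol\rho_N$, Lemma 3 and Gronwall's lemma give $W\lesssim N^{2-2s+}$. Therefore

$$\|\mathbf u_N-\mathbf u_{N/2}\|_{\mathcal X}\lesssim N^{r-s+}+N^{r+11/6-2s+}\lesssim N^{-(s-r)/2},\tag{17}$$

because $s>11/6$ and $\varepsilon$ is small.

*A common time interval.* Choose $N_0$ so that the bounds (17) for $N>N_0$ sum to less than $1$. Choose $T\in(0,1]$ with $\|\mathbf u_{N_0}\|_{\mathcal X}\le R-2$ on $[0,T]$.

Suppose that $T_M\ge T$ for $N_0\le M\le N/2$. Then (17) gives $\|\mathbf u_N\|_{\mathcal X}\le R-1$ on $[0,\min(T,T_N)]$, which forces $T_N\ge T$. By induction, all $\mathbf u_N$ with $N\ge N_0$ exist on $[0,T]$, and they converge there by (17). By (13), the limit solves (2).

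*Uniqueness.* Let $\tilde u$ be a solution in the same class with the same data, and put $v=\tilde u-u_N$. Then

$$\mathcal P_{u_N}v=[G(\tilde u)-G(u_N)]\nabla\partial\tilde u+Q(J\tilde u)-Q(Ju_N).$$

By (13), this has $H^{-1/6}$ norm $\lesssim\|\mathbf v\|_{\mathcal H}$. Lemma 3 applies to $v$ because $\mathcal P_{u_N}$ has smooth coefficients. It gives $\|\mathbf v(t)\|_{\mathcal H}\lesssim\|\mathbf v(0)\|_{\mathcal H}\to0$. ∎

Theorem C(i) follows by taking for $\mathbf U_N$ the Fourier truncation of the data to $|k|\le N$, with $\boldsymbol\rho_N=0$.

### The Einstein equations

Let $\Sigma_N$ be the part of $\Sigma$ with $|k|\le N$. Almost surely $\Sigma_1\ne0$, the $\Sigma_N$ converge in $C^\beta$ for every $\beta<s-1$, and $\|\Sigma_N-\Sigma_{N/2}\|_2\lesssim N^{1-s}$.

On a flat torus with $\tau\ne0$, equation (3) with a smooth nonzero trace-free divergence-free tensor has a unique smooth positive solution (Isenberg [I]). Let $\phi_N$ be the solution for $\Sigma_N$. It is $\mathcal F_N$-measurable.

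*Uniform bounds.* At a maximum of $\phi_N$ we have $\frac23\tau^2\phi_N^{12}\le|\Sigma_N|^2$. So $\phi_N\le b$ for some $b$ independent of $N$. It follows that

$$(-8\Delta+\tfrac23\tau^2b^4)\phi_N\ge b^{-7}|\Sigma_N|^2.$$

The Green function of this operator has a positive lower bound. Hence $\phi_N\gtrsim\|\Sigma_N\|_2^2\ge\|\Sigma_1\|_2^2>0$. Elliptic regularity now bounds $\phi_N$ in $W^{2,q}$ for every $q<\infty$. Together with Moser's inequalities it also gives $\|\phi_N\|_{H^{m+2}}\lesssim_mN^m$.

*Increments.* Put $\psi=\phi_N-\phi_{N/2}$. Then

$$-8\Delta\psi+\tfrac23\tau^2(\phi_N^5-\phi_{N/2}^5)-|\Sigma_N|^2(\phi_N^{-7}-\phi_{N/2}^{-7})=\phi_{N/2}^{-7}(\Sigma_N+\Sigma_{N/2})\cdot(\Sigma_N-\Sigma_{N/2}).$$

Multiply by $\psi$ and integrate. By monotonicity and the lower bound on $\phi_N$, the left side is $\gtrsim\|\psi\|_{H^1}^2$. For $0<\beta<\beta'<s-1$, the factor $\phi_{N/2}^{-7}(\Sigma_N+\Sigma_{N/2})$ is bounded in $C^{\beta'}$, so it multiplies $H^{-\beta}$ boundedly. Taking $\beta$ close to $s-1$ gives

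$$\|\psi\|_{H^1}\lesssim\|\Sigma_N-\Sigma_{N/2}\|_{H^{-\beta}}\lesssim N^{2-2s+\varepsilon}.\tag{18}$$

In particular $\phi_N$ converges to a positive solution $\phi$ of (3). The same monotonicity argument proves that it is unique.

*Wave coordinates.* The reduced Einstein equations read $g^{\alpha\beta}\partial_\alpha\partial_\beta g_{\mu\nu}=Q_{\mu\nu}(g,\partial g)$. After division by $-g^{00}$, they have the form (2) on $\mathcal O=\{g^{00}<0,\ (g^{ij})>0\}$. Define $\mathbf U_N$ by

$$g_{00}=-1,\qquad g_{0i}=0,\qquad g_{ij}=\phi_N^4\delta_{ij},$$

$$\partial_tg_{00}=2\tau,\qquad\partial_tg_{0i}=-2\partial_i\log\phi_N,\qquad\partial_tg_{ij}=-2\phi_N^{-2}(\Sigma_N)_{ij}-\tfrac23\tau\phi_N^4\delta_{ij}.$$

These data satisfy the constraints and the wave coordinate condition. By Choquet-Bruhat's theorem [CB], the smooth solutions $g_N$ of the reduced equations are vacuum metrics.

The uniform bounds give hypothesis (a). For (b), let $\xi_N$ collect the Gaussians with $N/2<|k|\le N$. Let $\mathcal M_N\xi_N$ have entry $-2\phi_{N/2}^{-2}(\Sigma_N-\Sigma_{N/2})$ in the slot $\partial_tg_{ij}$, and zero elsewhere. This map is $\mathcal F_{N/2}$-measurable, and by (13),

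$$\|\mathcal M_N\|\lesssim N^{-1/6}N^{-s-1/2}=N^{-s-2/3}.$$

Every other term in $\mathbf U_N-\mathbf U_{N/2}$ has $H^1\times L^2$ norm $\lesssim\|\psi\|_{H^1}$. So (18) gives (b).

By Proposition 4, $g_N$ converges in $C([0,T];\mathcal X)$ to the unique solution $g$ of the reduced equations in that class. The convergence holds in $C^1$, so $\mathrm{Ric}(g)=0$ in distributions.

Finally, $\Sigma=\phi^2(\mathrm{II}-\frac\tau3h)$ with $\phi\in C^1$, and $\Sigma\notin H^{s-1}$ almost surely. Hence $\mathrm{II}\notin H^{s-1}$. ∎

## References

[ACY] X. An, H. Chen, S. Yin, *Low regularity ill-posedness and shock formation for 3D ideal compressible MHD*, arXiv:2110.10647; and *The Cauchy problems for the 2D compressible Euler equations and ideal MHD system are ill-posed in $H^{7/4}(\mathbb R^2)$*, arXiv:2206.14003.

[AIT] A. Ai, M. Ifrim, D. Tataru, *The time-like minimal surface equation in Minkowski space: low regularity solutions*, Invent. Math. 235 (2024).

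[AZ] L. Andersson, H. Zhang, *Well-posedness for rough solutions of the 3D compressible Euler equations*, arXiv:2208.10132.

[BCST] N. Burq, N. Camps, C. Sun, N. Tzvetkov, *Probabilistic well-posedness for the nonlinear Schrödinger equation on the 2d sphere I: positive regularities*, preprint (2024).

[Bo] J. Bourgain, *Invariant measures for the Gross–Piatevskii equation*, J. Math. Pures Appl. 76 (1997).

[Bre] P. Brenner, *The Cauchy problem for symmetric hyperbolic systems in $L_p$*, Math. Scand. 19 (1966).

[Bri] B. Bringmann, *Almost sure local well-posedness for a derivative nonlinear wave equation*, Int. Math. Res. Not. (2021); arXiv:1809.00220.

[CB] Y. Fourès-Bruhat, *Théorème d'existence pour certains systèmes d'équations aux dérivées partielles non linéaires*, Acta Math. 88 (1952).

[CGI] N. Camps, L. Gassot, S. Ibrahim, *Refined probabilistic local well-posedness for a cubic Schrödinger half-wave equation*, arXiv preprint (September 2022).

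[DLMS] M. Disconzi, C. Luo, G. Mazzone, J. Speck, *Rough sound waves in 3D compressible Euler flow with vorticity*, Selecta Math. 28 (2022).

[DNY1] Y. Deng, A. Nahmod, H. Yue, *Invariant Gibbs measures and global strong solutions for nonlinear Schrödinger equations in dimension two*, Ann. of Math. 200 (2024).

[DNY2] Y. Deng, A. Nahmod, H. Yue, *Random tensors, propagation of randomness, and nonlinear dispersive equations*, Invent. Math. 228 (2022). The problem is numbered as in arXiv:2006.09285.

[EL] B. Ettinger, H. Lindblad, *A sharp counterexample to local existence of low regularity solutions to Einstein equations in wave coordinates*, Ann. of Math. 185 (2017).

[I] J. Isenberg, *Constant mean curvature solutions of the Einstein constraint equations on closed manifolds*, Class. Quantum Grav. 12 (1995).

[K] T. Kato, *The Cauchy problem for quasi-linear symmetric hyperbolic systems*, Arch. Rational Mech. Anal. 58 (1975).

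[KR] S. Klainerman, I. Rodnianski, *Rough solutions of the Einstein-vacuum equations*, Ann. of Math. 161 (2005).

[KRS] S. Klainerman, I. Rodnianski, J. Szeftel, *The bounded $L^2$ curvature conjecture*, Invent. Math. 202 (2015).

[L] H. Lindblad, *Counterexamples to local existence for quasilinear wave equations*, Math. Res. Lett. 5 (1998).

[LR] J. Luk, I. Rodnianski, *Nonlinear interaction of impulsive gravitational waves for the vacuum Einstein equations*, Camb. J. Math. 5 (2017).

[M] A. Majda, *Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables*, Springer, 1984.

[R] W. Rudin, *Some theorems on Fourier coefficients*, Proc. Amer. Math. Soc. 10 (1959).

[ST] H. Smith, D. Tataru, *Sharp local well-posedness results for the nonlinear wave equation*, Ann. of Math. 162 (2005).

[T] M. Taylor, *Partial Differential Equations III: Nonlinear Equations*, Springer.

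[W] Q. Wang, *Rough solutions of the 3-D compressible Euler equations*, Ann. of Math. 195 (2022).
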